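\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pee}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fE}{\mathfrak E}
\newcommand{\hA}{\widehat A}
\newcommand{\hL}{\widehat L}
\newcommand{\hmu}{\hat\mu}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title[Stability of Fourier-Mukai transforms and Picard bundles]
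{On the stability of Fourier-Mukai transforms and Picard bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a coherent sheaf on a complex abelian variety of any
dimension is Gieseker stable if and only if the Fourier-Mukai
transforms of its large twists are slope stable for the dual
polarization. As applications, we realize every moduli space of
semistable sheaves on an abelian variety as a compact moduli space
of vector bundles, and we prove the stability of Picard bundles
of subvarieties of arbitrary dimension.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect_intro}

The Fourier-Mukai transform was introduced in \cite{Muk1} and was
applied to moduli problems in \cite{Muk2}. Since then it has been a
basic problem to decide when the transform of a stable sheaf is
stable. For a line bundle of large degree on a curve embedded in
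its Jacobian, the transform is a Picard bundle. Its stability was
proved by Kempf \cite{Kem} in degree $2g-1$ and by Ein-Lazarsfeld
\cite{EL} in all larger degrees, and Y.~Li \cite{Li} treated
bundles of higher rank on the curve. On abelian surfaces, sheaves
of degree zero were studied by Fahlaoui-Laszlo \cite{FL} and
Maciocia \cite{Mac}. Yoshioka showed that on a surface the
transform can destroy stability \cite{Yos1}, but that it preserves
Gieseker stability once the degree is sufficiently large
\cite{Yos2}. On abelian $3$-folds, Maciocia-Piyaratne \cite{MP}
studied the effect of the transform on Bridgeland stability.
To our knowledge, the asymptotic preservation of stability for
sheaves has remained open in every dimension at least $3$.

In this paper, we settle the asymptotic problem in all dimensions.
Let $A$ be a complex abelian variety of dimension $g$, and $L$ be
an ample line bundle on $A$. Let $\Phi: D^b(A) \to D^b(\hA)$ be
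the Fourier-Mukai transform, where $\hA = \Pic^0(A)$. The dual
polarization of $\hA$ is $\hL = \det \Phi(L)^{-1}$. For a coherent
sheaf $E$ on $A$, put
$$\Phi_m(E) = \Phi(E \otimes L^m).$$
When $m$ is large, this is a vector bundle whose fiber at
$\alpha \in \hA$ is $H^0(E \otimes L^m \otimes \alpha)$.
Gieseker stability is understood as in \cite{HL}, so that the
support of $E$ may have any dimension and may be reducible or
nonreduced.

\begin{theorem} \label{intro_thm}
Let $\fE$ be a bounded family of nonzero coherent sheaves on $A$.
There exists $m_0$ with the following property for all $m \ge m_0$
and $E \in \fE$. The sheaf $E$ is Gieseker stable (respectively,
semistable, polystable) with respect to $L$ if and only if the
vector bundle $\Phi_m(E)$ is slope stable (respectively,
semistable, polystable) with respect to $\hL$.

Moreover, $\Phi_m$ takes the Harder-Narasimhan filtration of a
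pure sheaf in $\fE$, and every Jordan-H\"older filtration of a
semistable sheaf in $\fE$, to a filtration of the same kind for
slope stability.
\end{theorem}

Note that the conclusion is slope stability, although the
hypothesis is only Gieseker stability. As a first application,
every moduli space of semistable sheaves on $A$ is a union of
connected components of a moduli space on $\hA$, and these
components parametrize only slope polystable vector bundles.
For instance, the moduli spaces of ideal sheaves in the
Donaldson-Thomas theory of an abelian $3$-fold are, up to a factor
$\hA$, compact moduli spaces of slope stable bundles. As a second
application, the Picard bundles of large twists are stable for every
subvariety of $A$, whatever its dimension and singularities.

Theorem~\ref{intro_thm} is proved in Sect.~\ref{sect_main}. The main
point is Proposition~\ref{key}, which says that a saturated subsheaf
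of $\Phi_m(E)$ of maximal slope is the transform of a subsheaf of
$E$. A subsheaf of $\Phi_m(E)$ is a family of spaces of sections,
and Lemma~\ref{mult} shows that its slope limits the growth of
these spaces under multiplication by $H^0(L^t)$. We compare this
with the lower bounds given by the Brunn-Minkowski inequality and
by Macaulay's theorem.

Several of the tools come from other contexts. The passage to the
limit over multiplication maps in Lemma~\ref{hom} is Pardini's
covering trick \cite{Par}. The comparison of twists by $L$ with
twists of the transform underlies the cohomological rank functions
of Jiang-Pareschi \cite{JP}. Multiplication of sections was used to
detect Gieseker stability by \'Alvarez-C\'onsul and King \cite{AK}.
The use of initial terms together with the Brunn-Minkowski
inequality is taken from the theory of Newton-Okounkov bodies
\cite{KK, LM}.

In Sect.~\ref{sect_com}, we show that the dual polarization cannot
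be replaced by an arbitrary one, and comment on the other hypotheses.

\section{\bf The bundles $\Phi_m(E)$ and main results}
\label{sect_main}

\subsection{\bf The definition and the slope of $\Phi_m(E)$}
\label{subsect_def}
$\,$
\smallskip

Let $\cP$ be the normalized Poincar\'e bundle on $A \times \hA$,
and $p, q$ be the two projections. We identify a point
$\alpha \in \hA$ with the corresponding line bundle on $A$, and
write $\cP_x$ for the line bundle on $\hA$ given by $x \in A$.
For a coherent sheaf $F$ on $A$, put $F(m) = F \otimes L^m$,
$P_F(m) = \chi(F(m))$, and
$$\Phi(F) = Rq_*(p^*F \otimes \cP), \qquad
\Phi^0(F) = q_*(p^*F \otimes \cP).$$
The functor $\Phi$ is an equivalence \cite{Muk1}. The functor
$\Phi^0$ is left exact, and $\Phi^0(F)$ is torsion free.
If $F$ runs through a bounded family, then so do the sheaves
$F \otimes \alpha$. Hence for $m$ large, depending only on the family,
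$\Phi_m(F) = \Phi^0(F(m))$ is a vector bundle of rank $P_F(m)$.

Let $\phi_L: A \to \hA$ be the isogeny defined by $L$. By
\cite[Proposition~3.11]{Muk1},
\begin{equation} \label{mukai}
\phi_{L^t}^* \Phi(L^t) \cong H^0(L^t) \otimes L^{-t}
\qquad (t \ge 1).
\end{equation}
Put $\theta = c_1(\hL)/\chi(L)$. Then (\ref{mukai}) gives
$$\phi_L^*\theta = c_1(L), \qquad
\theta^g = \frac{g!}{\chi(L)}, \qquad
\ch \Phi(L^t) = t^g \chi(L) e^{-\theta/t}.$$

\begin{definition} \label{def_slope}
For a sheaf $\cG$ of positive rank on $\hA$, we put
$$\deg \cG = \frac{\chi(L)}{(g-1)!} \, c_1(\cG) \cdot \theta^{g-1},
\qquad \mu(\cG) = \frac{\deg \cG}{\rk \cG}.$$
If $\cG$ is torsion free, then $\mu_{\max}(\cG)$ and
$\mu_{\min}(\cG)$ denote the largest and the smallest slope in its
Harder-Narasimhan filtration.
\end{definition}

This is a positive multiple of the usual slope for $\hL$, and
$\mu(\Phi(L^t)) = -g/t$. Since $\Phi$ is an equivalence,
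Riemann-Roch gives an identity of polynomials in $t$:
\begin{equation} \label{RR}
P_F(m-t) = \chi\big(\Phi(L^t), \Phi_m(F)\big)
= t^g \chi(L) \int_{\hA} e^{\theta/t} \ch \Phi_m(F).
\end{equation}
Comparing the coefficients of $1$ and $t$, we obtain for large $m$
\begin{equation} \label{slope}
\mu(\Phi_m(F)) = - \frac{P_F'(m)}{P_F(m)}.
\end{equation}

Let $p_F$ be $P_F$ divided by its leading coefficient. Let $E$ and
$F$ have the same dimension. If $p_F(m) < p_E(m)$ for $m \gg 0$,
which we write as $p_F < p_E$, then $p_F/p_E$ eventually increases
to $1$. So its logarithmic derivative is eventually positive.
By (\ref{slope}), for $m$ large depending only on $P_E$ and $P_F$,
\begin{equation} \label{sign}
\mu(\Phi_m(E)) - \mu(\Phi_m(F)) \ \text{ and } \ p_E(m) - p_F(m)
\ \text{ have the same sign,}
\end{equation}
where the sign may be zero.

\subsection{\bf A relation between slopes and multiplication of sections}
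\label{subsect_rel}
$\,$
\smallskip

Write $[x]_+ = \max(x, 0)$. It is essential that the following
estimate has no error term depending on the rank.

\begin{lemma} \label{hom}
Let $Q$ be a torsion free sheaf on $\hA$ with
$\mu_{\max}(Q) \le \lambda$, and let $t \ge 1$. Then for general
$\gamma \in \hA$,
$$\dim \Hom\big(\Phi(L^t \otimes \gamma), Q\big)
\le e^{t\lambda} \rk Q.$$
\end{lemma}
\begin{proof}
Let $\cG$ be torsion free of rank $r$ on $\hA$. In our
normalization, the Le Potier-Simpson estimate \cite[Sect.~3.3]{HL}
reads
\begin{equation} \label{LS}
h^0(\cG) \le \frac{r}{\chi(L)}
\left[ \frac{\mu_{\max}(\cG)}{g} + C_r \right]_+^g,
\end{equation}
where $C_r$ depends only on $r$, $A$ and $L$. Let $[N]$ be
multiplication by $N$ on $\hA$. It multiplies divisor classes by
$N^2$, and finite pull-backs preserve slope semistability
\cite[Lemma~3.2.2]{HL}. Thus
$\mu_{\max}([N]^*\cG) = N^2 \mu_{\max}(\cG)$. Also,
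$$h^0([N]^*\cG) = \sum_{x \in A[N]} h^0(\cG \otimes \cP_x),$$
and each of the $N^{2g}$ terms is at least the generic value of
$h^0(\cG \otimes \cP_x)$. Apply (\ref{LS}) to $[N]^*\cG$, divide by
$N^{2g}$, and let $N \to \infty$. For general $x \in A$, we get
\begin{equation} \label{LS2}
h^0(\cG \otimes \cP_x) \le \frac{r}{\chi(L)}
\left[ \frac{\mu_{\max}(\cG)}{g} \right]_+^g.
\end{equation}

Now take $\cG = \Phi(L^t)^* \otimes Q$. It has rank
$t^g\chi(L) \rk Q$, and $\mu_{\max}(\cG) \le g/t + \lambda$ by
(\ref{mukai}). So the right side of (\ref{LS2}) is at most
$[1 + t\lambda/g]_+^g \rk Q \le e^{t\lambda} \rk Q$. Finally,
$\Phi(L^t) \otimes \cP_x^{-1}$ is the transform of the translate
$L^t \otimes \phi_{L^t}(x)$ of $L^t$ by \cite[(3.1)]{Muk1}, and
$\phi_{L^t}$ is surjective.
\end{proof}

Let $G \subset \Phi^0(F)$ be a subsheaf. For $\alpha \in \hA$,
denote by
$$G_\alpha \subset H^0(F \otimes \alpha)$$
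the image of the fiber of $G$ at $\alpha$. For general $\alpha$,
we have $\dim G_\alpha = \rk G$. If $F \to F'$ is a homomorphism
and $G' \subset \Phi^0(F')$ is the image of $G$, then $G'_\alpha$
is the image of $G_\alpha$. A dot between two spaces of sections
denotes the span of all products.

\begin{lemma} \label{mult}
Let $F$ be a coherent sheaf on $A$, and $G \subset \Phi^0(F)$ be a
nonzero subsheaf. Let $t \ge 1$ be an integer and $\nu$ be a real number.

{\rm (i)} If $\mu_{\min}(G) \ge -\nu$, then for general $\alpha$,
$$\dim \big( H^0(L^t) \cdot G_\alpha \big) \le e^{t\nu} \rk G.$$

{\rm (ii)} Assume that $Q = \Phi^0(F)/G$ is zero, or is torsion free
with $\mu_{\max}(Q) \le -\nu$. Then for general $\beta \in \hA$,
there is a subspace $W \subset H^0(F(-t) \otimes \beta)$ of
codimension at most $e^{-t\nu} \rk Q$ such that
$$H^0(L^t \otimes \alpha \otimes \beta^{-1}) \cdot W \subset G_\alpha
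\qquad \text{for all } \alpha \in \hA.$$
\end{lemma}
\begin{proof}
(i) Fix a general $\alpha$, and consider the vector bundle
$$U = q_*\big(p^*(L^t \otimes \alpha) \otimes \cP^{-1}\big)
= [-1]^* \Phi(L^t \otimes \alpha).$$
Put $H = H^0(F(t) \otimes \alpha)$. Multiplication of sections
defines a homomorphism
$$\psi: G \otimes U \to H \otimes \cO_{\hA}.$$
Let $H_0 \subset H$ be the annihilator of the kernel of the induced
linear map $H^* \to \Hom(G \otimes U, \cO_{\hA})$. Then $\psi$
factors through $H_0 \otimes \cO_{\hA}$. Since
$\mu_{\max}([-1]^*G^*) \le \nu$, Lemma~\ref{hom} gives
$$\dim H_0 \le \dim \Hom(U, G^*) \le e^{t\nu} \rk G.$$
The fiber of $U$ at the point $\alpha$ is $H^0(L^t)$. Evaluating
$\psi$ at this point, we see that $H^0(L^t) \cdot G_\alpha \subset H_0$.

(ii) Let $W$ be the kernel of the composition
$$\Hom(L^t \otimes \beta^{-1}, F)
\to \Hom\big(\Phi(L^t \otimes \beta^{-1}), \Phi^0(F)\big)
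\to \Hom\big(\Phi(L^t \otimes \beta^{-1}), Q\big).$$
Lemma~\ref{hom} bounds its codimension. For $w \in W$, the map
$\Phi^0(w)$ factors through $G$. Taking fibers at $\alpha$ gives
the required inclusion.
\end{proof}

\subsection{\bf Growth of spaces of sections on $\Pee^n$}
\label{subsect_growth}
$\,$
\smallskip

Let $n \ge 1$ and $T = \C[X_0, \ldots, X_n]$, so that
$T_t = H^0(\Pee^n, \cO(t))$. Put
$$\Delta_k = \{ a \in \Z_{\ge 0}^n \,|\, a_1 + \cdots + a_n \le k \}.$$
Then $k^n/n! \le |\Delta_k| \le (k+n)^n/n!$.

\begin{lemma} \label{growth}
Let $\cF$ be a torsion free sheaf of rank $\rho$ on $\Pee^n$ whose
restriction to a general line is a sum of line bundles of degrees
at most $k$, where $k \in \Z$. Let $V \subset H^0(\cF)$ be a nonzero
subspace. Then $k \ge 0$, and the following hold.

{\rm (i)} $\dim (T_1 \cdot V) \ge \big(1 + \frac{n}{k+1}\big) \dim V$.

{\rm (ii)} Assume that $V \supset T_u \cdot V'$, where $u \ge 0$ and
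$V' \subset H^0(\cF(-u))$ generates $\cF(-u)$ at the generic point.
Then there are real numbers $x_1, \ldots, x_\rho \in [u, k+n]$ such
that for all integers $t \ge n$,
$$\dim V = \sum_{i=1}^\rho \frac{x_i^n}{n!}, \qquad
\dim (T_t \cdot V) \ge \sum_{i=1}^\rho \frac{(x_i + t - n)^n}{n!}.$$
\end{lemma}
\begin{proof}
Choose a general point $o \in \Pee^n$, an affine chart with linear
coordinates $z_1, \ldots, z_n$ centered at $o$, and a local basis
$f_1, \ldots, f_\rho$ of $\cF$ at $o$. The chart trivializes
$\cO(1)$. Order the terms $z^a f_i$ first by the total degree of $a$,
then lexicographically in $a$, and then by $i$. The initial term of a
nonzero section is the smallest term in its Taylor expansion. Let
$S_i$ be the set of all $a$ such that $z^a f_i$ is the initial term of
an element of $V$. Initial terms are compatible with multiplication
by monomials. Hence
\begin{equation} \label{layers}
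\dim V = \sum_i |S_i|, \qquad
\dim (T_t \cdot V) \ge \sum_i |S_i + \Delta_t|.
\end{equation}
A section vanishing at $o$ to order greater than $k$ vanishes on the
general line through $o$, and so is zero. Thus $k \ge 0$ and
$S_i \subset \Delta_k$.

(i) Regard $S_i$ as a set of monomials $X^a$ of degree $k$ in $n+1$
variables. Give the pair $(X^a, X_jX^a)$ the weight $a_j + 1$. The
pairs starting from a given element of $S_i$ have total weight $k+n+1$.
The pairs ending at a given monomial of degree $k+1$ have total weight
at most $k+1$. So $(k+1) |S_i + \Delta_1| \ge (k+n+1) |S_i|$.

(ii) Since $o$ is general, $V'$ spans the fiber at $o$. So every
$f_i$ is the initial term of an element of $V'$, and
$\Delta_u \subset S_i$ for all $i$. Define $x_i > 0$ by
$|S_i| = x_i^n/n!$. Then $u \le x_i \le k+n$. Let
$\Sigma \subset \mathbb R^n$ be the convex hull of $\Delta_{t-n}$.
Taking integer parts, we see that
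$$\big(S_i + [0,1]^n\big) + \Sigma \subset (S_i + \Delta_t) + [0,1]^n.$$
The Brunn-Minkowski inequality gives
$|S_i + \Delta_t| \ge (x_i + t - n)^n/n!$. Now use (\ref{layers}).
\end{proof}

\begin{lemma} \label{macaulay}
There exist $\delta > 0$ and $d_0$, depending only on $n$, with the
following property. Let $M$ be a graded $T$-module generated by
finitely many elements of degree $0$. If $d \ge d_0$ and
$\dim M_d \le \delta d^n$, then
$$\dim M_{d+1} \le \left(1 + \frac{n - 1/2}{d}\right) \dim M_d.$$
\end{lemma}
\begin{proof}
The module $M$ has a filtration whose quotients are cyclic and
generated in degree $0$. So we may assume that $M = T/J$. By
Macaulay's theorem \cite[Sect.~4.2]{BH}, among the subspaces of $T_d$
of a given dimension, the lexicographic segment generates the
smallest subspace of $T_{d+1}$. So we may assume that $J$ is
generated by a lexicographic segment in degree $d$.

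Put $b = \lfloor d/(2n) \rfloor$. The number of monomials of degree $d$
not divisible by $X_0^b$ is $\binom{d+n}{n} - \binom{d-b+n}{n}$.
Choose $\delta$ and $d_0$ so that this is at least $\delta d^n$ for
$d \ge d_0$. Then $J$ contains all monomials of degree $d$ or $d+1$
which are divisible by $X_0^b$.

Fix $0 \le i < b$. Let $B$ and $B'$ be the sets of monomials $w$ in
$X_1, \ldots, X_n$, of degrees $d-i$ and $d-i+1$ respectively, such
that $X_0^i w \notin J$. Every divisor of degree $d-i$ of an element
of $B'$ lies in $B$. The weights used for Lemma~\ref{growth}~(i), now
in $n$ variables, give $(d-i+1)|B'| \le (d-i+n)|B|$. Since
$$\frac{n-1}{d-i+1} \le \frac{2n(n-1)}{(2n-1)d} \le \frac{n-1/2}{d},$$
the lemma follows by summing over $i$.
\end{proof}

\subsection{\bf Subsheaves of maximal slope}
\label{subsect_max}
$\,$
\smallskip

Throughout this subsection, we work in the following setting.

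\begin{assumption} \label{assumption}
The line bundle $L$ is very ample, and $\fE$ is a bounded family of
pure sheaves of dimension $n \ge 1$. The constants $c_i$, the
constants in $O(\cdot)$, and the meaning of ``$m$ large'' depend
only on $A$, $L$ and $\fE$.
\end{assumption}

For $E \in \fE$, let $Y \subset A$ be the subscheme defined by the
zeroth Fitting ideal of $E$. Then $E$ is an $\cO_Y$-module, and the
schemes $Y$ form a bounded family. Choose $n+1$ sections of $L$
without common zeros on $Y$. They define a finite morphism
$\pi: Y \to \Pee^n$ and maps $T_t \to H^0(L^t)$. By boundedness,
there is an integer $c_0 \ge 1$ such that for all $E \in \fE$ and
$\gamma \in \hA$, the sheaf $\cO_Y \otimes \gamma$ is $c_0$-regular
and all sections of $\cO_Y(c_0) \otimes \gamma$ extend to $A$. Since
$\pi_*$ preserves regularity, we have surjections
\begin{equation} \label{surj}
H^0(L^{c_0} \otimes \gamma) \otimes \cO_{\Pee^n}
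\to \pi_*(\cO_Y(c_0) \otimes \gamma) \to 0.
\end{equation}

If $F$ is a pure $n$-dimensional $\cO_Y$-module, then $\pi_*F$ is
torsion free. Let $\rho(F)$ and $\hmu(F)$ be the rank and the usual
slope of $\pi_*F$. They depend only on $P_F$, and
$P_F(m) = \rho(F) m^n/n! + \cdots$. Let $\hmu_{\max}(F)$ be the
largest value of $\hmu$ on the nonzero $\cO_Y$-submodules of $F$.
A subsheaf of $F$ is saturated if the quotient is pure of dimension
$n$ or zero. We will use Grothendieck's lemma
\cite[Lemma~1.7.9]{HL}: on the pure $n$-dimensional quotients of a
bounded family of $n$-dimensional sheaves, $\hmu$ is bounded below,
and those quotients whose $\hmu$ is at most a given constant form a
bounded family. In particular, $\hmu_{\max}(E) = O(1)$ for $E \in \fE$.

\begin{lemma} \label{split}
There is a constant $c_1$ with the following property. If $F$ is a
pure $n$-dimensional $\cO_Y$-module with $\rho(F) \le \rho(E)$, then
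the restriction of $\pi_*F$ to a general line is a sum of line
bundles of degrees at most $\hmu_{\max}(F) + c_1$.
\end{lemma}
\begin{proof}
This is a standard argument (compare \cite[Sect.~3.3]{HL}). Let
$\cF_1 \subset \cdots \subset \cF_l = \pi_*F$ be the
Harder-Narasimhan filtration, with slopes $\mu_1 > \cdots > \mu_l$.
Let $i$ be the first index with $\mu_i - \mu_{i+1} > c_0$, and put
$i = l$ if there is none. By (\ref{surj}), $\pi_*\cO_Y$ is a quotient
of a sum of copies of $\cO(-c_0)$. Hence the map
$\pi_*\cO_Y \otimes \cF_i \to \pi_*F/\cF_i$ vanishes, and $\cF_i$
comes from an $\cO_Y$-submodule of $F$. Therefore
$$\mu_1 \le \mu_i + c_0 \rho(F) \le \hmu_{\max}(F) + c_0 \rho(E).$$
By the Grauert-M\"ulich theorem \cite[Sect.~3.1]{HL}, consecutive
degrees in the generic splitting type of a slope semistable sheaf on
$\Pee^n$ differ by at most $1$. So all degrees in the generic
splitting type of $\pi_*F$ are at most $\mu_1 + \rho(E)$.
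\end{proof}

\begin{proposition} \label{key}
Under Assumption~\ref{assumption}, there is a bounded family
$\mathfrak F$ such that the following holds for $m$ large and
$E \in \fE$. If $G \subset \Phi_m(E)$ is a nonzero saturated subsheaf
with $\mu(G) = \mu_{\max}(\Phi_m(E))$, then
$$G = \Phi_m(F)$$
for a saturated subsheaf $F \subset E$ belonging to $\mathfrak F$.
\end{proposition}
\begin{proof}
Put $\nu = -\mu(G)$. The sheaf $G$ is slope semistable, and every
nonzero subsheaf of $\Phi_m(E)/G$ has slope at most $-\nu$.
By (\ref{slope}),
\begin{equation} \label{key.1}
\nu \le \frac{P_E'(m)}{P_E(m)} = \frac{n}{m} + O(m^{-2}).
\end{equation}

\smallskip\noindent
{\it Step 1: the quotients of $G$.}
Let $F'$ be a pure $n$-dimensional $\cO_Y$-module with
$\rho(F') \le \rho(E)$, and let $G' \subset \Phi^0(F'(m))$ be a
nonzero quotient of $G$. Then $\mu_{\min}(G') \ge -\nu$. For general
$\alpha$, regard $G'_\alpha$ as a space of sections of
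$\pi_*(F'(m) \otimes \alpha)$. By Lemma~\ref{split}, we may apply
Lemma~\ref{growth} with
$k = \lfloor m + \hmu_{\max}(F') + c_1 \rfloor$. Comparing
Lemma~\ref{growth}~(i) with Lemma~\ref{mult}~(i) for $t = 1$, we get
\begin{equation} \label{key.2}
1 + \frac{n}{k+1} \le e^\nu.
\end{equation}
Together with (\ref{key.1}), this gives $k \ge m - O(1)$. Next, the
multiples by $T_m$ of one nonzero element of $G'_\alpha$ form a space
of dimension $\binom{m+n}{n}$. By Lemma~\ref{mult}~(i) for $t = m$,
this number is at most $e^{m\nu} \rk G'$. So there are constants
$c_2$ and $c_3 > 0$ such that
\begin{equation} \label{key.3}
\hmu_{\max}(F') \ge -c_2, \qquad \rk G' \ge c_3 m^n.
\end{equation}
Finally, take $F' = E$ and $G' = G$. Then $k = m + O(1)$, and
(\ref{key.1}) and (\ref{key.2}) yield
\begin{equation} \label{key.4}
\nu = \frac{n}{m} + O(m^{-2}).
\end{equation}
In particular, $\nu > 0$.

\smallskip\noindent
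{\it Step 2: the subsheaf $F$.}
Among the saturated subsheaves $F \subset E$ with
$G \subset \Phi^0(F(m))$, choose one with $\rho(F)$ minimal. If
$F_1 \subsetneq F$ is saturated, then the map
$G \to \Phi^0((F/F_1)(m))$ is nonzero by minimality. So (\ref{key.3})
applies to $F/F_1$ and to the image of this map.

Take for $F/F_1$ the last Harder-Narasimhan factor of $F$ with respect
to $\hmu$. We get $\hmu(F) \ge \hmu_{\max}(F/F_1) \ge -c_2$. Let
$\mathfrak F$ be the family of all nonzero saturated subsheaves with
$\hmu \ge -c_2$ of members of $\fE$. It is independent of $m$, and it
is bounded by Grothendieck's lemma. Choose $c_4$ such that all members
of $\mathfrak F$ and their twists by $\hA$ are $c_4$-regular. For $m$
large, $\Phi_m(F)$ is a vector bundle of rank $P_F(m)$. Put
$$Q = \Phi_m(F)/G \subset \Phi_m(E)/G.$$
Then Lemma~\ref{mult}~(ii) applies to $G \subset \Phi^0(F(m))$.
We must show that $Q = 0$.

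\smallskip\noindent
{\it Step 3: $\rk Q = O(m^{n - 1/2})$.}
Choose a constant $0 < \epsilon < 1/2$ so small that, with
$u = \lfloor \epsilon m \rfloor$ and $m$ large, we have
$P_F(m) - P_F(m-u) < c_3 m^n$ for all members of $\mathfrak F$.
Lemma~\ref{mult}~(ii) with $t = u$ gives $\beta \in \hA$ and
$W \subset H^0(F(m-u) \otimes \beta)$ such that
\begin{equation} \label{key.5}
H^0(L^u \otimes \alpha \otimes \beta^{-1}) \cdot W \subset G_\alpha
\qquad \text{for all } \alpha,
\end{equation}
and
\begin{equation} \label{key.6}
\dim W \ge P_F(m-u) - \rk Q > \rk G - c_3 m^n.
\end{equation}

Let $F_1$ be the saturation in $F$ of the image of
$W \otimes L^{u-m} \otimes \beta^{-1} \to F$. We claim that $F_1 = F$.
Let $\alpha$ be general. The line bundle
$L^u \otimes \alpha \otimes \beta^{-1}$ is a translate of $L^u$, and
so it has a section $\sigma$ which is a nonzerodivisor on $F$.
By (\ref{key.5}),
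$$\sigma \cdot W \subset G_\alpha \cap H^0(F_1(m) \otimes \alpha).$$
By (\ref{key.6}), the image of $G$ in $\Phi^0((F/F_1)(m))$ has rank
less than $c_3 m^n$. If $F_1 \ne F$, this contradicts (\ref{key.3}).
The claim is proved.

Again let $\alpha$ be general, and put
$$\cF = \pi_*(F(m) \otimes \alpha), \qquad
V' = H^0(L^{c_0} \otimes \alpha \otimes \beta^{-1}) \cdot W.$$
By the claim and (\ref{surj}), $V'$ generates $\cF(c_0 - u)$ at the
generic point of $\Pee^n$. By (\ref{key.5}),
$T_{u - c_0} \cdot V' \subset G_\alpha$. Since
$\hmu_{\max}(F) \le \hmu_{\max}(E)$, we may apply
Lemma~\ref{growth}~(ii) to $V = G_\alpha$ with $k = m + O(1)$.
We obtain numbers $x_1, \ldots, x_{\rho(F)}$ with
\begin{equation} \label{key.7}
\epsilon m - O(1) \le x_i \le m + O(1), \qquad
\rk G = \sum_i \frac{x_i^n}{n!}.
\end{equation}
Take $t = \lfloor \sqrt m \rfloor$. Lemma~\ref{growth}~(ii) and
Lemma~\ref{mult}~(i) give
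$$\sum_i \big( x_i^n + n(t-n) x_i^{n-1} \big)
\le \sum_i (x_i + t - n)^n \le e^{t\nu} \sum_i x_i^n.$$
By (\ref{key.4}), $e^{t\nu} = 1 + nt/m + O(1/m)$. Subtracting
$\sum_i x_i^n$ and multiplying by $m/(nt)$, we get
$$\sum_i x_i^{n-1} (m - x_i) \le O(m^{n - 1/2}).$$
By (\ref{key.7}), each summand is at least $-O(m^{n-1})$, and so each
is at most $O(m^{n-1/2})$. Since $x_i \ge \epsilon m - O(1)$, it
follows that $x_i \ge m - O(\sqrt m)$ for all $i$. Therefore
$$\rk Q = P_F(m) - \sum_{i=1}^{\rho(F)} \frac{x_i^n}{n!}
= O(m^{n - 1/2}).$$

\smallskip\noindent
{\it Step 4: $Q = 0$.}
Apply Lemma~\ref{mult}~(ii) with $t = 1$, a general $\beta$, and
$\alpha = \beta$. We obtain $W_1 \subset H^0(F(m-1) \otimes \beta)$
of codimension at most $e^{-\nu} \rk Q$ such that
$T_1 \cdot W_1 \subset G_\beta$. Consider the graded $T$-module
$$M = \Big( \bigoplus_{j \ge c_4} H^0(F(j) \otimes \beta) \Big)
\Big/ \, T \cdot W_1.$$
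It is generated in degree $c_4$, because $\pi_*(F \otimes \beta)$ is
$c_4$-regular. Since $G_\beta$ has codimension $\rk Q$ in
$H^0(F(m) \otimes \beta)$,
$$\dim M_{m-1} \le e^{-\nu} \rk Q, \qquad \dim M_m \ge \rk Q.$$
By Step 3, for $m$ large Lemma~\ref{macaulay} applies to a shift of
$M$, with $d = m - 1 - c_4$. Hence
$$\rk Q \le \left( 1 + \frac{n - 1/2}{d} \right) e^{-\nu} \rk Q.$$
If $\rk Q > 0$, then $\nu \le (n - 1/2)/d$, which contradicts
(\ref{key.4}) for $m$ large. So $\rk Q = 0$. Since $Q$ is torsion
free, $Q = 0$.
\end{proof}

\subsection{\bf Proof of the theorem and applications}
\label{subsect_app}
$\,$
\smallskip

\begin{proof}[Proof of Theorem~\ref{intro_thm}]
Replace $L$ by $L^3$, and $\fE$ by the family of sheaves
$E \otimes L^j$ with $0 \le j \le 2$. This changes neither notion of
stability, so we may assume that $L$ is very ample. We may also assume
that all members of $\fE$ have the same dimension $n$. If $n = 0$,
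then $\Phi_m$ takes a composition series of $E$ to a filtration whose
quotients are line bundles of degree zero. So $E$ and $\Phi_m(E)$ are
both semistable, and each is stable exactly when $E$ has length $1$.

Let $n \ge 1$. If $E$ is not pure, let $E_0 \subset E$ be its maximal
subsheaf of dimension $n_0 < n$. The sheaves $E/E_0$, and hence the
sheaves $E_0$, are bounded by Grothendieck's lemma. By (\ref{slope}),
$\Phi_m(E_0)$ has slope $-n_0/m + O(m^{-2})$. So for $m$ large,
neither $E$ nor $\Phi_m(E)$ is semistable.

Now we may work under Assumption~\ref{assumption}. Enlarge the family
$\mathfrak F$ of Proposition~\ref{key} so that it contains all nonzero
saturated $F \subset E$ with $p_F \ge p_E$, for all $E \in \fE$. It is
still bounded. Take $m$ so large that Proposition~\ref{key} holds,
that all members of $\mathfrak F$ and the corresponding quotients have
locally free transforms, and that (\ref{sign}) holds for the finitely
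many Hilbert polynomials involved.

If $E$ is not stable, then it has a proper nonzero saturated subsheaf
$F$ with $p_F \ge p_E$. By (\ref{sign}), the proper subbundle
$\Phi_m(F)$ has slope at least $\mu(\Phi_m(E))$. If $E$ is not
semistable, then both inequalities can be made strict.

Conversely, let $E$ be semistable, and let $G \subset \Phi_m(E)$ be a
nonzero saturated subsheaf of maximal slope. By Proposition~\ref{key},
$G = \Phi_m(F)$ with $F \in \mathfrak F$. We have $p_F \le p_E$ and
$\mu(G) \ge \mu(\Phi_m(E))$. By (\ref{sign}), both are equalities.
So $\Phi_m(E)$ is slope semistable. If $E$ is stable, then $F = E$,
and so $\Phi_m(E)$ is slope stable.

The Harder-Narasimhan factors of the pure members of $\fE$ and the
Jordan-H\"older factors of the semistable members form bounded
families. Applying what we have proved to these families, and using
(\ref{sign}), we obtain the assertions on filtrations.

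Finally, if $E$ is polystable, then $\Phi_m(E)$ is a sum of slope
stable bundles of equal slope. If $\Phi_m(E)$ is slope polystable,
then $E$ is semistable, with Jordan-H\"older factors $E_i$, say. A
saturated subsheaf of the same slope in a polystable bundle is a
direct summand. So $\Phi_m(E) \cong \bigoplus_i \Phi_m(E_i)$, and
$E \cong \bigoplus_i E_i$ because $\Phi$ is an equivalence.
\end{proof}

Let $M_A(v)$ be the projective moduli space of Gieseker semistable
sheaves on $(A, L)$ with Chern character $v$. Let $v_m$ be the Chern
character of their images under $\Phi_m$, and let $M_{\hA}(v_m)$ be
the corresponding moduli space on $(\hA, \hL)$.

\begin{corollary} \label{cor_moduli}
For $m \gg 0$, the functor $\Phi_m$ induces an isomorphism of schemes
from $M_A(v)$ onto a union of connected components of $M_{\hA}(v_m)$.
All sheaves parametrized by these components are locally free, and the
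Gieseker stable ones are slope stable.
\end{corollary}
\begin{proof}
The semistable sheaves $E$ with $\ch(E) = v$ and their Jordan-H\"older
factors $E_i$ are bounded \cite[Theorem~3.3.7]{HL}. By
Theorem~\ref{intro_thm}, the bundles $\Phi_m(E_i)$ are slope stable for
$m \gg 0$. By (\ref{RR}), they have the same reduced Hilbert polynomial
with respect to $\hL$. So $\Phi_m(E)$ is Gieseker semistable, with
Jordan-H\"older factors $\Phi_m(E_i)$.

In a flat family, the condition that the transform or the inverse
transform be a sheaf is open, and where it holds the transformed family
is flat \cite[Sect.~1]{Muk2}. Semistability is also open. Hence
$\Phi_m$ is an open immersion of the stacks of semistable sheaves. Its
image is closed under S-equivalence, since an iterated extension of the
$\Phi_m(E_i)$ is the transform of an iterated extension of the $E_i$.
Therefore $M_A(v) \to M_{\hA}(v_m)$ is an open immersion. Its image is
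closed because $M_A(v)$ is projective.
\end{proof}

\begin{remark} \label{rmk_dt}
Let $g = 3$, and let $I_k(A, b)$ be the moduli space of ideal sheaves
of subschemes $Z \subset A$ of dimension at most $1$ with
$\chi(\cO_Z) = k$ and curve class $b$, as in \cite{MNOP}. Then
$I_k(A, b) \times \hA$ is a moduli space $M_A(v)$ of rank-$1$ sheaves,
all of which are stable. By Corollary~\ref{cor_moduli}, it is a compact
open subscheme of a moduli space of slope stable vector bundles on $\hA$.
\end{remark}

A vector bundle on a compact K\"ahler manifold carries a
Hermitian-Einstein metric exactly when it is slope polystable
\cite{UY}. So Theorem~\ref{intro_thm} gives a metric criterion which
applies also to singular sheaves and to torsion sheaves.

\begin{corollary} \label{cor_HE}
A nonzero coherent sheaf $E$ on $A$ is Gieseker polystable if and only
if, for $m \gg 0$, the bundle $\Phi_m(E)$ carries a Hermitian-Einstein
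metric with respect to the flat K\"ahler form in $c_1(\hL)$. \qed
\end{corollary}

\begin{corollary} \label{cor_picard}
Let $X$ be an irreducible projective variety, and $f: X \to A$ be a
finite morphism which is birational onto its image. Put $H = f^*L$.
Let $B$ be a line bundle on $X$, or more generally a torsion free sheaf
which is Gieseker stable with respect to $H$. Then for $m \gg 0$, the
Picard bundle on $\hA$ with fibers
$$H^0(X, B \otimes H^m \otimes f^*\alpha)$$
is slope stable with respect to $\hL$.
\end{corollary}
\begin{proof}
This bundle is $\Phi_m(f_*B)$. The saturated subsheaves of $B$ and of
$f_*B$ both correspond to the subspaces of the generic stalk of $B$,
and $f_*$ preserves Hilbert polynomials. So $f_*B$ is Gieseker stable,
and Theorem~\ref{intro_thm} applies.
\end{proof}

\section{\bf Other polarizations}
\label{sect_com}

In this section, we look at the limits of Theorem~\ref{intro_thm}.
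First, the polarization on $\hA$ matters, even for the structure sheaf
of a curve.

\begin{proposition} \label{other}
Let $A = C_1 \times C_2$ be a product of elliptic curves. Regard $C_1$
and $C_2$ as the two axes, and put $Z = C_1 \cup C_2$ and
$L = \cO_A(Z)$. Let $D_i$ be the class of a fiber of the restriction
map $\hA \to \Pic^0(C_i)$. Then,

{\rm (i)} $\cO_Z$ is Gieseker stable with respect to $L$;

{\rm (ii)} if $H$ is a polarization of $\hA$ with
$H \cdot D_1 \ne H \cdot D_2$, then $\Phi_m(\cO_Z)$ is not slope
semistable with respect to $H$ for $m \gg 0$.
\end{proposition}
\begin{proof}
(i) We have $P_{\cO_Z}(m) = 2m - 1$. The proper nonzero saturated
subsheaves of $\cO_Z$ are $F_i = \cO_{C_i}(-o)$, where $o$ is the
origin. They satisfy $P_{F_i}(m) = m - 1 < m - 1/2$.

(ii) The transform of a line bundle of positive degree on an elliptic
curve has degree $-1$. So for $m \ge 2$, $\Phi_m(F_i)$ has rank $m-1$
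and first Chern class $-D_i$, while $\Phi_m(\cO_Z)$ has rank $2m-1$ and
first Chern class $-D_1 - D_2$. If $H \cdot D_1 < H \cdot D_2$, then
$$-\frac{H \cdot D_1}{m-1} > -\frac{H \cdot D_1 + H \cdot D_2}{2m-1}$$
for $m \gg 0$. The other case is symmetric.
\end{proof}

\begin{remark} \label{rmk_final}

\

\smallskip\noindent
(i) The birationality of $f$ in Corollary~\ref{cor_picard} cannot be
dropped. If $f: X \to A$ is a double cover, then $f_*\cO_X$ is a direct
sum, and so is its transform. For an arbitrary finite $f$,
Theorem~\ref{intro_thm} shows that the Picard bundle is slope stable for
$m \gg 0$ exactly when $f_*B$ is Gieseker stable.

\smallskip\noindent
(ii) We have not computed $m_0$. Nor do we know, for $g \ge 3$, whether
the embedding in Corollary~\ref{cor_moduli} is surjective for $m \gg 0$.
\end{remark}

\begin{thebibliography}{MNOP}

\bibitem[AK]{AK} L. \'Alvarez-C\'onsul, A. King,
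{\em A functorial construction of moduli of sheaves}.
Invent. Math. {\bf 168} (2007), 613--666.

\bibitem[BH]{BH} W. Bruns, J. Herzog,
{\em Cohen-Macaulay rings}. Revised edition,
Cambridge University Press, 1998.

\bibitem[EL]{EL} L. Ein, R. Lazarsfeld,
{\em Stability and restrictions of Picard bundles, with an application
to the normal bundles of elliptic curves}. In: Complex projective
geometry, London Math. Soc. Lecture Note Ser. {\bf 179} (1992), 149--156.

\bibitem[FL]{FL} R. Fahlaoui, Y. Laszlo,
{\em Transform\'ee de Fourier et stabilit\'e sur les surfaces
ab\'eliennes}. Compositio Math. {\bf 79} (1991), 271--278.

\bibitem[HL]{HL} D. Huybrechts, M. Lehn,
{\em The geometry of moduli spaces of sheaves}. Second edition,
Cambridge University Press, 2010.

\bibitem[JP]{JP} Z. Jiang, G. Pareschi,
{\em Cohomological rank functions on abelian varieties}.
Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 53} (2020), 815--846.

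\bibitem[KK]{KK} K. Kaveh, A. G. Khovanskii,
{\em Newton-Okounkov bodies, semigroups of integral points, graded
algebras and intersection theory}. Ann. of Math. {\bf 176} (2012),
925--978.

\bibitem[Kem]{Kem} G. Kempf,
{\em Rank $g$ Picard bundles are stable}.
Amer. J. Math. {\bf 112} (1990), 397--401.

\bibitem[LM]{LM} R. Lazarsfeld, M. Musta\c t\u a,
{\em Convex bodies associated to linear series}.
Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009), 783--835.

\bibitem[Li]{Li} Y. Li,
{\em Spectral curves, theta divisors and Picard bundles}.
Internat. J. Math. {\bf 2} (1991), 525--550.

\bibitem[Mac]{Mac} A. Maciocia,
{\em Gieseker stability and the Fourier-Mukai transform for abelian
surfaces}. Quart. J. Math. Oxford {\bf 47} (1996), 87--100.

\bibitem[MP]{MP} A. Maciocia, D. Piyaratne,
{\em Fourier-Mukai transforms and Bridgeland stability conditions on
abelian threefolds}. Algebr. Geom. {\bf 2} (2015), 270--297.

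\bibitem[MNOP]{MNOP} D. Maulik, N. Nekrasov, A. Okounkov,
R. Pandharipande,
{\em Gromov-Witten theory and Donaldson-Thomas theory, I}.
Compos. Math. {\bf 142} (2006), 1263--1285.

\bibitem[Muk1]{Muk1} S. Mukai,
{\em Duality between $D(X)$ and $D(\hat X)$ with its application to
Picard sheaves}. Nagoya Math. J. {\bf 81} (1981), 153--175.

\bibitem[Muk2]{Muk2} S. Mukai,
{\em Fourier functor and its application to the moduli of bundles on an
abelian variety}. Adv. Stud. Pure Math. {\bf 10} (1987), 515--550.

\bibitem[Par]{Par} R. Pardini,
{\em The Severi inequality $K^2 \ge 4\chi$ for surfaces of maximal
Albanese dimension}. Invent. Math. {\bf 159} (2005), 669--672.

\bibitem[UY]{UY} K. Uhlenbeck, S.-T. Yau,
{\em On the existence of Hermitian-Yang-Mills connections in stable
vector bundles}. Comm. Pure Appl. Math. {\bf 39} (1986), S257--S293.

\bibitem[Yos1]{Yos1} K. Yoshioka,
{\em Stability and the Fourier-Mukai transform. I}.
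Math. Z. {\bf 245} (2003), 657--665.

\bibitem[Yos2]{Yos2} K. Yoshioka,
{\em Stability and the Fourier-Mukai transform. II}.
Compos. Math. {\bf 145} (2009), 112--142.

\end{thebibliography}

\end{document}
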